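# THE DIMENSION OF A POSET OF WIDTH FOUR

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *dimension* of a poset is the least number of linear extensions whose intersection is the poset; it never exceeds the width. We prove that it is NP-complete to decide whether a poset of width at most 4 has dimension at most 3. This settles the complexity of dimension for bounded width: for fixed $w$, computing it is polynomial when $w\le3$ and NP-hard when $w\ge4$. For each $k\ge4$, testing for dimension at most $k$ is NP-complete on posets of width at most $\max\{8,k+1\}$. Boxicity is NP-hard on split graphs of leafage at most 8. We use chain decompositions and a rigid poset made of three chains.

## 1. INTRODUCTION

A *linear extension* of a finite poset $P$ is a linear order on its elements that contains the order of $P$. A *realizer* is a family of linear extensions whose intersection is $P$, and the *dimension* $\dim P$ is the least size of a realizer [6]. The *width* $w(P)$ is the largest size of an antichain. Dilworth [5] proved that $P$ splits into $w(P)$ chains. One linear extension per chain suffices to form a realizer, so $\dim P\le w(P)$ (Hiraguchi [9]).

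Dimension at most 2 can be tested in polynomial time [6,13]. Yannakakis [15] proved that testing for dimension at most $k$ is NP-complete for each fixed $k\ge3$. Bounding the height does not help [7,15], and dimension is hard even to approximate [4]. These reductions produce posets of unbounded width. A poset of bounded width has only polynomially many ideals, and hence many hard problems about its linear extensions yield to dynamic programming. Whether dimension is such a problem is a question dating from the 1980s; see [3,12]. The facts above handle width at most 3. We know of no earlier polynomial algorithm or hardness proof for any larger fixed width.

The question has an analogue in the work of Lin, McKee, and West [11]. The *leafage* of a chordal graph is the least number of leaves of a tree whose subtrees represent the graph by intersection. They bound it by the width of a poset of neighborhoods, giving each chain of a Dilworth decomposition its own pendant path. Computing leafage then amounts to finding how many of these leaves can be saved, which can be done in polynomial time [8]. As noted in [11], dimension is the analogous parameter for containment. Leclerc [10] proved, for $d\ge2$, that $\dim P\le d$ if and only if $P$ is the containment order of a family of subtrees of a tree with at most $d$ leaves. Thus Hiraguchi's bound also spends one leaf per chain.

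We show that for containment it is NP-complete to decide whether even one leaf can be saved. We build the poset chain by chain. In Section 2, three chains force the large-scale form of every realizer of size 3, while leaving room for any number of signals to travel side by side. In Sections 3 and 4, a fourth chain combines these signals one gate at a time. The result has dimension 3 if a given formula is satisfiable and dimension 4 otherwise. In Section 5 we treat higher dimensions, and we use the bound of [11] to transfer the result to chordal graphs.

A linear order *reverses* the ordered pair $(u,v)$ if $v$ precedes $u$ in it. A family of linear extensions is a realizer if and only if every pair $(u,v)$ with $u\not\le v$ is reversed by some member.

We reduce from *planar monotone rectilinear 3-SAT*, which de Berg and Khosravi [2] proved NP-complete. Each clause has at most three literals, either all positive or all negative. The formula comes with a drawing without crossings, in which the variables are disjoint segments on a horizontal axis. Each clause is a horizontal segment joined to its variables by vertical *legs*. Positive clauses lie above the axis and negative clauses lie below it. Hence if a leg of $C'$ lies between two legs of $C$ on the same side of the axis, then $C'$ is closer to the axis than $C$ is.

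## 2. THREE CHAINS AND A FRAME

We first reduce the existence of a realizer of size 3 to a collection of local choices.

A *point* is a pair $(t,i)$, where the *level* $t$ is an integer and the *column* $i$ is a real number. For $u=(s,i)$ and $v=(t,j)$, put $u\prec v$ if

$$t-s\ge3,\qquad\text{or}\qquad t-s=2\text{ and }i\le j,\qquad\text{or}\qquad t-s\in\{0,1\}\text{ and }i<j.$$

This relation is transitive. Indeed, if $u\prec v\prec w$ and the levels of $u$ and $w$ differ by at most 2, then the column decreases in neither step and increases in at least one. Points whose levels are congruent modulo 3 form a chain.

A *pattern* is a finite set $X$ of points together with a set $B$ of *broken pairs*. A broken pair $(u,w)$ consists of points of $X$ such that $u\prec w$ and the levels differ by at most 1. We require:

$(*)$ If $(u,w)\in B$ and $u\prec v\prec w$ with $v\in X$, then $(u,v)\in B$ or $(v,w)\in B$.

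The column of such a point $v$ lies strictly between those of $u$ and $w$. Write $u<v$ when $u\prec v$ and $(u,v)\notin B$. By $(*)$, the relation $<$ is a partial order on $X$.

A *demand* is a pair $(u,v)$ with $u\not\le v$ such that the level of $u$ is at most that of $v$. The levels of a demand differ by at most 2. Each demand is of one of three kinds:

1. a broken pair;
2. a *vertical* demand, in which $v$ is one level above $u$ in the same column;
3. a *backward* demand, in which $v$ lies in a column to the left of $u$.

The *window* $W_t$ is the subposet formed by the points of $X$ at levels $t-1,t,t+1$. A *schedule* is a choice of a linear extension $M_t$ of $W_t$ for each integer $t$, such that every demand is reversed by some $M_t$. A demand whose levels differ by 2, 1, or 0 lies in one, two, or three windows, respectively.

The *reflection* $(t,i)\mapsto(-t,-i)$ reverses $\prec$. It carries patterns to patterns, with the two entries of each broken pair exchanged. It carries schedules to schedules, with each list read backward.

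Choose $T$ so that all levels of $X$ lie in $[-T,T]$. Choose eight columns $f_1<g_1<\dots<f_4<g_4$ to the right of all columns of $X$. The *frame* consists of all points in these columns with levels from $-T-5$ to $T+5$. Adding the frame, with no new broken pairs, preserves $(*)$. Let $P(X,B)$ be the resulting poset.

**LEMMA 1.** Every realizer of $P(X,B)$ has at least three members. A realizer with three members can be indexed as $L_0,L_1,L_2$ so that, for every $t$, the extension $L_{t\bmod3}$ puts all points of $X$ with level at most $t+1$ before all points of $X$ with level at least $t+2$.

**Proof:** For $|t|\le T+4$ and $1\le j\le4$, the pair
$$F(t,j)=\big((t-1,g_j),\,(t+1,f_j)\big)$$
is a demand. Let $\kappa(t,j)$ be a member of the realizer that reverses it. Every point with level at most $t+1$ and column less than $f_j$ is below $(t+1,f_j)$ in the poset. Every point with level at least $t+2$ is above $(t-1,g_j)$. Hence:

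(1) $\kappa(t,j)$ puts every point with level at most $t+1$ and column less than $f_j$ before every point with level at least $t+2$.

For $i<j$, it follows that $\kappa(t,j)$ reverses neither $F(t+1,i)$ nor $F(t+2,i)$. Therefore $\kappa(t,j_1)$, $\kappa(t+1,j_2)$, $\kappa(t+2,j_3)$ are distinct whenever $j_1>j_2>j_3$. This proves the first claim.

When the realizer has three members, any two of these determine the third. Comparing consecutive triples in the list $(4,3,2)$, $(4,3,1)$, $(4,2,1)$, $(3,2,1)$ yields
$$\kappa(t+2,2)=\kappa(t+2,1),\qquad \kappa(t+1,3)=\kappa(t+1,2),\qquad \kappa(t,4)=\kappa(t,3)$$
for $-T-4\le t\le T+2$. Thus $\kappa(t,j)$ is independent of $j$ when $|t|\le T+2$. In this range any three consecutive values of $t$ give distinct extensions, so we may name them $L_{t\bmod 3}$. The second claim now follows from (1), and for other $t$ it is vacuous. ∎

**THEOREM 1.** The poset $P(X,B)$ has dimension 3 if and only if the pattern $(X,B)$ has a schedule.

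**Proof:** Given a realizer indexed as in Lemma 1, let $M_t$ be the restriction of $L_{t\bmod3}$ to $W_t$. A demand $(u,v)$ of $X$ is reversed by some $L_r$. This extension lists the windows $W_t$ with $t\equiv r\pmod 3$ one after another, in increasing order. Since $v$ precedes $u$ and its level is not smaller, $u$ and $v$ lie in the same one of these windows. Hence we have a schedule.

Conversely, suppose that a schedule is given. Append to $M_t$ the frame points at levels $t-1,t,t+1$, column by column from left to right. Within each column use the level order $t,\,t-1,\,t+1$. The result is a linear extension of the enlarged window. A backward demand involving a frame point is reversed in every window containing it. A vertical demand in the frame is reversed in the window centered at its upper point. Thus we have a schedule for the enlarged pattern.

For $r\in\{0,1,2\}$, let $L_r$ be the concatenation of the enlarged lists $M_t$ with $t\equiv r\pmod3$, in increasing order of $t$. This is a linear extension, since $u<v$ never holds when $u$ has the larger level. The three extensions reverse all demands. Any other pair $(u,v)$ with $u\not\le v$ has $u$ at a larger level than $v$. It is reversed by the extension in which $v$ lies at the top level of a window. Hence the dimension is at most 3, and Lemma 1 gives equality. ∎

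## 3. WIRES, GATES, AND STOPPERS

We now convert an instance $\Phi$ of planar monotone rectilinear 3-SAT into a pattern. A *wire* is a set of points at consecutive levels in one column. Wires will carry the values of literals from the variables to the clauses, as is usual in planar reductions.

Choose a center in the segment of each variable. Slide the positive legs to the right of the center and the negative legs to its left, keeping their order. The variable $x$ is represented by a point, also called $x$, at level 0 in the column of its center.

We describe the *upper half* of the pattern, which represents the positive clauses. Each positive leg starts a wire at level 1, in the column of the leg. If $p$ is the first point of a wire starting at a leg of $x$, then we break the pair $(x,p)$. Each wire runs upward until it is consumed by a *device*.

Devices are placed one at a time, at *base levels* $10,20,30,\dots$. In a device with base level $t$, we write $a_r$ for the point $(t+r,a)$. The new columns of a device are chosen just to the right of its rightmost input, before any column used earlier. There are two kinds of devices, shown in Fig. 1.

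A *gate* has two input wires, in columns $a<b$, with no other running wire between them. The inputs end at $a_0$ and $b_0$. The gate has new columns $c<d<e$ and new points $c_{-1},c_0,c_1,d_0$. Its output is a new wire starting at $e_1$. Its broken pairs are
$$(a_0,b_0),\quad(a_0,c_1),\quad(b_0,d_0),\quad(c_0,d_0),\quad(c_0,e_1).$$

A *stopper* has one input wire, in column $a$, which ends at $a_0$. It has new columns $b<c$, new points $b_0,c_1,a_2$, and no output. Its broken pairs are $(a_0,b_0)$ and $(a_0,c_1)$.

```
 level             gate                      stopper

  t+2     .     .     .     .    e2       a2    .     .
  t+1     .     .    c1     .    e1       .     .    c1
  t      a0    b0    c0    d0    .        a0   b0     .
  t-1    a-1   b-1   c-1    .    .        a-1   .     .
  t-2    a-1   b-2    .     .    .        a-2   .     .
         (the point at level t-2 in column a is a-2 in both)
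```

*Fig. 1. The points of a gate and of a stopper.*

Process the positive clauses in order of increasing distance from the axis. When the turn of a clause comes, all wires between its wires have been consumed. While the clause has at least two running wires, feed the leftmost two into a gate and regard the output as a wire of the clause. Feed the one remaining wire into a stopper.

For the *lower half*, reflect the drawing through the origin, apply the same procedure to the negative clauses, and reflect the result back. The two halves share the points at level 0. Let $X$ be the set of all points and $B$ the set of all broken pairs. The construction takes polynomial time, and it has the following isolation property.

(2) Consider a device with base level $t$. The points at levels $t-2,\dots,t+2$ in the range of columns that it spans all belong to the device or to its wires. Similarly, the points at levels $-2,\dots,2$ within the segment of a variable $x$ are $x$ and points of its wires.

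**LEMMA 2.** The pair $(X,B)$ is a pattern, and $P(X,B)$ has width at most 4.

**Proof:** By reflection, it suffices to verify $(*)$ in the upper half. By (2), the points between the two entries of a broken pair are as follows.

- Between $x$ and a first point $p$ lie only first points $p'$ of other wires of $x$, and $(x,p')\in B$.
- In a gate, only $b_0$ lies between $a_0$ and $c_1$, and $(a_0,b_0)\in B$. Only $c_0$ lies between $b_0$ and $d_0$, and only $d_0$ lies between $c_0$ and $e_1$; in both cases we use $(c_0,d_0)\in B$.
- In a stopper, only $b_0$ lies between $a_0$ and $c_1$, and $(a_0,b_0)\in B$.

No point lies between the entries of any other broken pair.

Let $C$ consist of $a_0$ and $d_0$ from each gate and $b_0$ from each stopper, in both halves. The two points from one gate are comparable, and different devices have base levels at least 10 apart. Hence $C$ is a chain. Every broken pair within a single level meets $C$. Therefore the remaining points, including the frame, form three chains according to their levels modulo 3. ∎

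## 4. SCHEDULES AND SATISFYING ASSIGNMENTS

We prove that $(X,B)$ has a schedule exactly when $\Phi$ is satisfiable. Given a schedule, call a point of a wire in the upper half *early* if it precedes the previous point of the wire in the window centered at its own level. A wire is *loaded* if its second point is early. Loaded wires in the lower half are defined by reflection.

**LEMMA 3.** In any schedule, the output of a gate with two loaded inputs is loaded, and the input of a stopper is not loaded.

**Proof:** We work in the upper half. Let $u,v,w$ be successive points of a wire, with $v$ at level $s$. Suppose that $v$ is early. Since $u<w$, the points occur in $M_s$ in the order $v,u,w$. The demand $(v,w)$ must therefore be reversed in $M_{s+1}$, so $w$ is early. Thus all points of a loaded wire after the first are early.

Consider a gate with base level $t$ and loaded inputs. In $M_t$, the point $a_0$ precedes $a_{-1}$ and $b_0$ precedes $b_{-1}$. We make the following deductions.

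1. Since $a_{-1}<c_1$, the demand $(a_0,c_1)$ is not reversed in $M_t$. Hence it is reversed in $M_{t+1}$.
2. Since $b_0<c_1$ and $a_0<d_0$, the point $b_0$ precedes $d_0$ in $M_{t+1}$. It also does so in $M_t$, since $b_{-1}<d_0$. Hence $(b_0,d_0)$ is reversed in $M_{t-1}$.
3. Since $c_{-1}<d_0$ and $b_0<c_0$, the point $c_{-1}$ precedes $c_0$ in $M_{t-1}$. Hence $(c_{-1},c_0)$ is reversed in $M_t$.
4. Since $c_{-1}<e_1$, the point $c_0$ precedes $e_1$ in $M_t$. Hence $(c_0,e_1)$ is reversed in $M_{t+1}$.
5. Since $c_0<e_2$, the point $e_1$ precedes $e_2$ in $M_{t+1}$. Hence $(e_1,e_2)$ is reversed in $M_{t+2}$.

Thus the output is loaded.

Now consider a stopper with base level $t$. The backward demand $(b_0,a_2)$ lies only in $W_{t+1}$. Since $a_0<a_2$ and $b_0<c_1$, the list $M_{t+1}$ contains $a_0,a_2,b_0,c_1$ in this order. Hence $(a_0,c_1)$ is reversed in $M_t$. Since $a_{-1}<c_1$, the point $a_{-1}$ precedes $a_0$ in $M_t$. Thus $a_0$ is not early, and the input is not loaded. ∎

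For a variable $x$, let $p_1,\dots,p_r$ be the first points of its upper wires, from left to right, and let $p_j^+$ be the point following $p_j$ on its wire. Let $q_1,\dots,q_s$ be the points of its lower wires at level $-1$, from left to right.

**LEMMA 4.** If $(X,B)$ has a schedule, then $\Phi$ is satisfiable.

**Proof:** Set $x$ true if $r\ge1$ and $p_r$ precedes $x$ in $M_0$. Otherwise set $x$ false.

Suppose that $x$ is false and $r\ge1$. The demand $(x,p_r)$ must be reversed in $M_1$. For each $j$ we have $p_j\le p_r$ and $x<p_j^+$, so $p_j$ precedes $p_j^+$ in $M_1$. Hence $(p_j,p_j^+)$ is reversed in $M_2$, and every upper wire of $x$ is loaded.

Suppose that $x$ is true and $s\ge1$. Since $q_1<p_r$, the point $q_1$ precedes $x$ in $M_0$. The reflection of the preceding argument shows that every lower wire of $x$ is loaded.

Thus the wire of every false literal is loaded. If all literals of some clause were false, then by Lemma 3 the outputs of all its gates would be loaded. Its stopper would have a loaded input, which Lemma 3 forbids. ∎

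**LEMMA 5.** If $\Phi$ is satisfiable, then $(X,B)$ has a schedule.

**Proof:** Fix a satisfying assignment. *Mark* the wire of each false literal, and mark the output of a gate when both its inputs are marked. No input of a stopper is marked. We define $M_t$ for $t\ge0$; for $t<0$ we use the reflected rules.

Sort $W_t$ by column, and within each column by level. If a point at level $t$ lies on a wire, move it to the front of its column when the wire is marked and to the back when it is not. Call the result the *plain order* of $W_t$; it is a linear extension. A backward demand is reversed by the plain order of every window containing it. A vertical demand on a marked wire is reversed by the plain order centered at its upper point. On an unmarked wire, it is reversed by the plain order centered at its lower point.

We obtain $M_t$ from the plain order by rearranging certain *blocks*. By (2), each block consists of all points of $W_t$ in an interval of columns, so it is consecutive in the plain order. Replacing a block by any linear extension of it again gives a linear extension of $W_t$. It therefore suffices to check the broken pairs and the other demands whose two points lie in one block.

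*Variables.* In $M_0$, take the block $q_1\cdots q_s\,x\,p_1\cdots p_r$. Move $x$ to its end if $x$ is true and to its front if $x$ is false. This is allowed because $x$ is incomparable to the other points of the block. If $x$ is false, then we also use the block
$$p_1\cdots p_r\;x\;p_1^+\cdots p_r^+$$
in $M_1$. If $x$ is true, then we use the reflected arrangement in $M_{-1}$.

Each pair $(x,p_j)$ is reversed in $M_0$ or $M_1$, and each pair $(q_j,x)$ is reversed in $M_0$ or $M_{-1}$. The other demands in the block of $M_0$ join comparable points on one level, so every linear extension reverses them. The other demands in the block of $M_1$ involve only levels 1 and 2. They are reversed in $M_2$, which is plain, since the wires concerned are marked.

*Stoppers.* In $M_t$, use the block $a_{-1}\,b_0\,c_1\,a_0$. This reverses both broken pairs. The other demands in the block are $(a_{-1},a_0)$ and $(b_0,a_0)$. The first is reversed in $M_{t-1}$, since the input is unmarked, and the second is reversed in $M_{t+1}$.

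*Gates.* In Case 1, both inputs are marked. In Case 2, the input in column $b$ is unmarked. In Case 3, only the input in column $b$ is marked. We use the following blocks, leaving column $a$ of $M_{t-1}$ in plain order.

| Case | $M_{t-1}$ | $M_t$ | $M_{t+1}$ |
|---|---|---|---|
| 1 | $b_{-1}\,b_{-2}\,c_{-1}\,d_0\,b_0\,c_0$ | $a_0\,a_{-1}\,b_0\,b_{-1}\,c_0\,c_{-1}\,c_1\,d_0\,e_1$ | $b_0\,c_1\,a_0\,d_0\,e_1\,c_0\,e_2$ |
| 2 | $b_{-2}\,b_0\,b_{-1}\,c_0\,c_{-1}\,d_0$ | $a_0\,a_{-1}\,b_{-1}\,c_{-1}\,d_0\,b_0\,c_1\,e_1\,c_0$ | $b_0\,c_1\,a_0\,c_0\,d_0\,e_2\,e_1$ |
| 3 | $b_{-1}\,b_{-2}\,b_0\,c_0\,c_{-1}\,d_0$ | $a_{-1}\,b_0\,b_{-1}\,c_{-1}\,c_1\,a_0\,d_0\,e_1\,c_0$ | $a_0\,d_0\,b_0\,c_0\,c_1\,e_2\,e_1$ |

The order within each block is generated by those of the following relations whose points lie in the block:
$$\begin{gathered}
a_{-1}<b_{-1};\qquad b_{-2},b_{-1}<c_{-1};\qquad b_{-2},a_{-1}<b_0;\qquad b_{-1},a_0,b_0<c_0;\\
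c_{-1},a_0<d_0;\qquad c_{-1},b_0<c_1;\qquad d_0,c_1<e_1;\qquad c_0,d_0,c_1<e_2.
\end{gathered}$$
Each of the nine lists respects these relations.

The backward demands within levels $t-1$ and $t$ are reversed by $M_t$ in Case 1 and by $M_{t-1}$ in Cases 2 and 3, because those lists are sorted by column. The only other backward demands inside a block are $(e_1,c_1)$, whose points are comparable, and $(d_0,c_1)$. The next table gives a window that reverses each demand still to be checked.

| Demands | Case 1 | Case 2 | Case 3 |
|---|---|---|---|
| $(b_{-2},b_{-1})$ | $t-1$ | $t-2$ | $t-1$ |
| $(a_{-1},a_0)$ | $t$ | $t$ | $t-1$ |
| $(b_{-1},b_0)$ | $t$ | $t-1$ | $t$ |
| $(c_{-1},c_0)$ | $t$ | $t-1$ | $t-1$ |
| $(a_0,b_0),\ (a_0,c_1)$ | $t+1$ | $t+1$ | $t$ |
| $(b_0,d_0),\ (c_0,d_0)$ | $t-1$ | $t$ | $t+1$ |
| $(c_0,c_1),\ (c_0,e_1)$ | $t+1$ | $t$ | $t$ |
| $(d_0,c_1)$ | $t$ | $t+1$ | $t$ |
| $(e_1,e_2)$ | $t+2$ | $t+1$ | $t+1$ |

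The entries $t-2$ and $t+2$, and the entry for $(a_{-1},a_0)$ in Case 3, come from the plain order. All demands are now reversed. ∎

**THEOREM 2.** It is NP-complete to decide whether a poset of width at most 4 has dimension at most 3. This holds even when a partition into four chains is given.

**Proof:** A realizer can be verified in polynomial time. Given $\Phi$, we construct $P(X,B)$ and the four chains of Lemma 2 in polynomial time. By Theorem 1 and Lemmas 1, 4, and 5, this poset has dimension at most 3 if and only if $\Phi$ is satisfiable. ∎

**COROLLARY 1.** For fixed $w$, computing the dimension of posets of width at most $w$ takes polynomial time when $w\le3$ and is NP-hard when $w\ge4$.

**Proof:** When $w\le3$, the dimension is at most 3, and the values 1 and 2 can be recognized in polynomial time. When $w\ge4$, Theorem 2 applies. ∎

## 5. HIGHER DIMENSION AND BOXICITY

To raise the dimension, we combine two familiar constructions: splitting each element into a lower and an upper copy, and adding a standard example (see [14]).

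**LEMMA 6.** Given a nonempty poset $P$ of width at most 4 and an integer $m\ge1$, one can construct in polynomial time a poset $Q$ with $\dim Q=\dim P+m$ and $w(Q)\le\max\{8,m+4\}$.

**Proof:** The elements of $Q$ are $x'$ and $x''$ for $x\in P$, together with $a_1,\dots,a_m,b_1,\dots,b_m$. When $x\le y$ in $P$, put $x'\le y'$, $x''\le y''$, and $x'<y''$. Also put $x'<b_i$ and $a_i<x''$ for all $x$ and $i$, and put $a_i<b_j$ for $i\ne j$. This relation is transitive.

In a realizer of $Q$, the pairs $(a_i,b_i)$ are reversed by $m$ distinct extensions. Each of these puts every $x'$ before every $y''$. When $x\not\le y$, one of the other extensions must therefore put $y''$ before $x'$, and hence $y'$ before $x'$. The other extensions thus realize the lower copy of $P$, so $\dim Q\ge\dim P+m$.

For the reverse inequality, take a realizer of $P$. In each member, replace every $x$ by $x'x''$, put the elements $a_i$ first, and put the elements $b_i$ last. These extensions reverse $(x',y')$, $(x'',y'')$, and $(x',y'')$ whenever $x\not\le y$. They also reverse all pairs $(x',a_i)$, $(x'',a_i)$, $(b_i,x')$, $(b_i,x'')$, and $(b_i,a_j)$. For each $i$, add an extension of the form
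$$\{a_j: j\ne i\},\quad \{x':x\in P\},\quad b_i,\quad a_i,\quad \{x'':x\in P\},\quad \{b_j:j\ne i\}.$$
These reverse the remaining pairs, namely $(x'',y')$, $(a_i,x')$, $(x'',b_i)$, $(a_i,a_j)$, $(b_j,b_i)$, and $(a_i,b_i)$.

Four chains covering $P$ give four lower and four upper chains in $Q$. Each lower chain can absorb one $b_i$, and each upper chain can absorb one $a_i$. This suffices when $m\le4$. When $m\ge5$, first form the $m-4$ chains $a_i<b_{i-1}$ for $5\le i\le m$, and then absorb the remaining eight elements. ∎

**THEOREM 3.** For each fixed $k\ge4$, it is NP-complete to decide whether a poset of width at most $\max\{8,k+1\}$ has dimension at most $k$.

**Proof:** Apply Lemma 6 with $m=k-3$ to the posets of Theorem 2. ∎

We now return to chordal graphs. The *boxicity* of a graph is the least number of interval graphs on its vertex set whose intersection is the graph. A *split graph* is one whose vertices can be partitioned into a clique and an independent set. Adiga, Bhowmick, and Chandran [1] transferred hardness from dimension to the boxicity of split graphs by joining two copies of a graph built from the poset. We follow their method and keep track of the leafage.

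We use Theorem 4 of [11]. It states that if $S$ is the set of simplicial vertices of a chordal graph $G$, then the leafage of $G$ is at most the width of the inclusion order on $\{N(v)-S: v\in S\}$.

**THEOREM 4.** It is NP-complete to decide whether a split graph of leafage at most 8 has boxicity at most 3.

**Proof:** Membership in NP is clear. Let $P$ be a poset of width at most 4 with $n\ge2$ elements. For $x\in P$ and $c\in\{1,2\}$, create vertices $k_x^c$ and $s_x^c$. The vertices $k_x^c$ form a clique, and the vertices $s_x^c$ form an independent set. Join $s_y^c$ to $k_x^c$ when $x\le y$, and join it to every $k_x^{3-c}$. Call this graph $G$.

The simplicial vertices of $G$ are the vertices $s_y^c$. For each $c$, their neighborhoods are ordered by inclusion as $P$ is. Thus eight chains cover these neighborhoods, and $G$ has leafage at most 8. It remains to show that the boxicity of $G$ is $\dim P$.

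Given a linear extension of $P$, let $h(x)$ be the position of $x$ counted from the end. Represent $s_x^1$ and $s_x^2$ by the points $h(x)$ and $-h(x)$. Represent $k_x^1$ and $k_x^2$ by the intervals $[-n,h(x)]$ and $[-h(x),n]$. The interval graphs obtained in this way from a realizer have intersection $G$.

Conversely, suppose that $G$ is the intersection of $d$ interval graphs. Take a representation of each and also its mirror image. Say that a representation *separates* $(x,y)$ in copy $c$ if the interval of $k_x^c$ lies entirely to the left of that of $s_y^c$. Every pair with $x\not\le y$ is separated in each copy by one of these $2d$ representations.

No representation separates pairs in both copies. If it did, then of the two clique vertices involved, the one whose interval ends first would miss both independent vertices, although it is adjacent to one of them. Hence for some $c$, at most $d$ representations separate all the required pairs in copy $c$.

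For each of these representations, let $\varphi(x)$ be the least right endpoint among the intervals of the vertices $k_z^c$ with $z\le x$. Since $\varphi$ is nonincreasing on $P$, some linear extension lists $P$ in nonincreasing order of $\varphi$. If $(x,y)$ is separated, then the left endpoint of the interval of $s_y^c$ exceeds $\varphi(x)$ and is at most $\varphi(y)$. Hence this extension reverses $(x,y)$. We obtain a realizer of size at most $d$, and Theorem 2 completes the proof. ∎

Testing for dimension at most $k$ on posets of width at most $w$ is polynomial when $k\le2$ or $k\ge w$. Theorems 2 and 3 prove NP-completeness for all other pairs $(k,w)$ except the six with $4\le k<w\le7$, which we leave open. Windows with $k$ levels may provide a way to treat these as well.

## References

[1] A. Adiga, D. Bhowmick, and L.S. Chandran, The hardness of approximating the boxicity, cubicity and threshold dimension of a graph, *Discrete Appl. Math.* 158 (2010), 1719–1726.

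[2] M. de Berg and A. Khosravi, Optimal binary space partitions for segments in the plane, *Internat. J. Comput. Geom. Appl.* 22 (2012), 187–205.

[3] S. Bova, R. Ganian, and S. Szeider, Model checking existential logic on partially ordered sets, *Proceedings of CSL-LICS 2014*.

[4] P. Chalermsook, B. Laekhanukit, and D. Nanongkai, Graph products revisited: tight approximation hardness of induced matching, poset dimension and more, *Proceedings of SODA 2013*, 1557–1576.

[5] R.P. Dilworth, A decomposition theorem for partially ordered sets, *Ann. Math.* 51 (1950), 161–166.

[6] B. Dushnik and E.W. Miller, Partially ordered sets, *Amer. J. Math.* 63 (1941), 600–610.

[7] S. Felsner, I. Mustață, and M. Pergel, The complexity of the partial order dimension problem: closing the gap, *SIAM J. Discrete Math.* 31 (2017), 172–189.

[8] M. Habib and J. Stacho, Polynomial-time algorithm for the leafage of chordal graphs, *Proceedings of ESA 2009*, *Lect. Notes Comp. Sci.* 5757, 290–300.

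[9] T. Hiraguchi, On the dimension of orders, *Sci. Rep. Kanazawa Univ.* 4 (1955), 1–20.

[10] B. Leclerc, Arbres et dimension des ordres, *Discrete Math.* 14 (1976), 69–76.

[11] I.-J. Lin, T.A. McKee, and D.B. West, The leafage of a chordal graph, *Discuss. Math. Graph Theory* 18 (1998), 23–48.

[12] R.H. Möhring, Computationally tractable classes of ordered sets, *Algorithms and Order* (I. Rival, ed.), Kluwer (1989), 105–193.

[13] A. Pnueli, A. Lempel, and S. Even, Transitive orientation of graphs and identification of permutation graphs, *Canad. J. Math.* 23 (1971), 160–175.

[14] W.T. Trotter, *Combinatorics and Partially Ordered Sets: Dimension Theory*, Johns Hopkins University Press (1992).

[15] M. Yannakakis, The complexity of the partial order dimension problem, *SIAM J. Algebraic Discrete Methods* 3 (1982), 351–358.
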